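\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsfonts,url}

\newtheorem*{tmnl}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{tm}{Theorem}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[tm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}
\pagestyle{plain}
\title{Specializing Abel--Jacobi sections and the Mordell--Lang theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

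\begin{abstract}
Given a subvariety $Z$ of an abelian scheme and a finitely generated group $\Gamma$ of sections, we study the fibers in which $Z$ meets $\Gamma$ more than it does generically. Over a curve with large monodromy we prove that, in all but finitely many degrees, only $O(T^{\varepsilon})$ such fibers have height at most $T$. Over an arbitrary base we prove that the remaining algebraic fibers are Zariski dense. In particular, there are pointed curves over number fields that avoid all proper Abel--Jacobi pullbacks of Brill--Noether loci at once.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $g\geq 2$ and $n\geq 1$. A vector of integers $(k;a_1,\dots,a_n)$ assigns to a smooth pointed curve $(C,p_1,\dots,p_n)$ of genus $g$ the line bundle
\begin{equation}\label{bundle}
\omega_C^{-\otimes k}(a_1p_1+\dots+a_np_n),
\end{equation}
and so defines an Abel--Jacobi section of a universal Picard variety over $\calM_{g,n}$. Pulling back a Brill--Noether locus along it gives the locus where \eqref{bundle} has at least a prescribed number of sections. The simplest example is the double ramification locus, the pullback of $W^0_0$. Holmes, Kass and Pagani \cite{hkp} used this description to compare extensions of its class to $\overline{\calM}_{g,n}$.

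Here we let the vector vary, and ask how many algebraic points lie on the union of all the proper loci obtained in this way. There are countably many of them, so a very general complex curve lies on none. But $\Qb$ is also countable, and it is not evident that even one algebraic point escapes.

The natural setting for the question is the following. Let $S$ be a smooth irreducible variety over $\Q$, let $A\to S$ be an abelian scheme of relative dimension $g$, let $\Gamma\subseteq A(S)$ be a finitely generated group of rank $r$, and let $Z\subseteq A$ be closed. We call a point $s$ of $S$ \emph{exceptional} if
\begin{equation}\label{exceptional}
\sigma(s)\in Z\quad\text{for some $\sigma\in\Gamma$ with }\sigma(S)\not\subseteq Z.
\end{equation}
At a point that is not exceptional, the intersection $Z_s\cap\Gamma_s$, whose structure is described by the Mordell--Lang theorem, is exactly the specialization of the generic intersection. When $Z$ is the zero section, the exceptional points are those where specialization fails to be injective on $\Gamma$, and they are controlled by the theorems of N\'eron \cite{neron} and Silverman \cite{silverman}. For general $Z$, Amoroso, Masser and Zannier \cite{amz} proved the version for tori of the following statement. To our knowledge the abelian version is open.

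\begin{conj}
If $S$ is a curve and $A$ has no isotrivial factor, then the exceptional points have bounded height. In particular there are finitely many of each degree.
\end{conj}

Our main result replaces finiteness by a subpolynomial bound.

\begin{tmnl}[Theorem~\ref{main}]
Let $S$ be a curve, let $g\geq2$, and assume that the monodromy of $A$ is Zariski dense in $\Sp_{2g}$. For every $d>42\,r\,|\chi(S(\C))|$ and every $\varepsilon>0$, the number of exceptional points of degree $d$ and height at most $T$ is $O(T^{\varepsilon})$.
\end{tmnl}

For comparison, the number of all points of degree $d$ and height at most $T$ on $\mathbb{P}^1$ has order $T^{d(d+1)}$. There is no restriction on the rank of $\Gamma$ or on the dimension of $Z$. In particular $Z$ may be a theta divisor, in which case the intersections are not unlikely and one expects infinitely many exceptional points in total.

Our second result needs no hypothesis on $S$ or on $A$.

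\begin{tmnl}[Theorem~\ref{second}]
The closed points of $S$ that are not exceptional are Zariski dense. If $S$ is open in an affine space $\mathbb{A}^m_F$ over a number field $F$ with $[F:\Q]>r$, then the exceptional points have density zero in $\calO_F^m$.
\end{tmnl}

We do not prove the conjecture itself, and our method says nothing about points whose degree over $\Q$ is at most $r$.

The difficulty in both theorems is that the height of $s$ gives no known bound for the size of the section $\sigma$ in \eqref{exceptional}. In Section~\ref{results} we avoid bounding $\sigma$ by letting it range over the compact group $\Gamma\otimes\Z_p$. All $d$ conjugates of an exceptional point satisfy \eqref{exceptional} with \emph{the same} $\sigma$. This imposes $d$ conditions depending on only $r$ parameters, and Theorem~\ref{second} follows by counting dimensions. For Theorem~\ref{main} we count rational points on the resulting $p$-adic subanalytic set. The main step is to show that it contains no algebraic arc along which all the conjugates move. We do this by transporting such an arc to the complex numbers and applying an Ax--Schanuel theorem. In Section~\ref{consequences} we return to pointed curves.

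Ge \cite{ge} extended Silverman's theorem to bases of higher dimension by bounding the height of intersections with flat subgroup schemes, and Barroero--Capuano--Ge--Tropeano \cite{bcgt} obtained nondensity results in the unlikely range. These results exclude a degeneracy locus. For the subvariety of $A^{r+1}$ relevant to \eqref{exceptional}, that locus is everything as soon as $r\geq1$ and the fibers of $Z$ have positive dimension. Our $p$-adic interpolation goes back to Skolem and Chabauty. The idea of gaining equations from the several embeddings of a number field is due to Wetherell and Siksek \cite{siksek}, and was combined with Ax--Schanuel theorems, for a fixed curve, by Dogra \cite{dogra} and Hast \cite{hast}. See \cite{dograsaha} for a $p$-adic approach to unlikely intersections in a fixed abelian variety. The passage from $p$-adic to complex power series is modeled on Lawrence--Venkatesh \cite{lv}, and Theorem~\ref{second} is in the spirit of the theorem of Maulik--Poonen \cite{mp} on N\'eron--Severi groups.

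Varieties over $\Q$ need not be geometrically connected, so varieties over number fields are included. Degrees of points are taken over $\Q$. Heights are absolute and multiplicative, and on a curve they are computed by means of a fixed nonconstant rational function.

\section{Background}

\subsection{Review of $p$-adic subanalytic sets}\label{subanalytic}

A subset of $\Q_p^N$ is \emph{subanalytic} if it is first-order definable in the field $\Q_p$ expanded by the functions on polydiscs $\Z_p^m$ given by convergent power series. Using charts, one also speaks of subanalytic subsets of a compact $p$-adic manifold. If $K$ is a finite extension of $\Q_p$, we regard a $K$-manifold as a $\Q_p$-manifold, and dimensions of subanalytic sets are always taken over $\Q_p$. We use the following standard facts \cite[Section~3]{dvdd}, \cite{vddhm}, \cite{hm}.

\begin{enumerate}
\item[(S1)] A subset of a compact manifold that is locally the zero set of finitely many analytic functions is subanalytic.
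\item[(S2)] Dimension does not increase on taking closures or images under subanalytic maps. For a subanalytic map $X\to Y$, the set of $y$ with $\dim X_y\leq\delta$ is subanalytic. If this set is all of $Y$, then $\dim X\leq\dim Y+\delta$. A subanalytic subset of dimension less than $N$ in an $N$-dimensional manifold has measure zero.
\item[(S3)] A surjective subanalytic map has a subanalytic section. A subanalytic map defined on a polydisc is analytic on some smaller polydisc.
\end{enumerate}

\subsection{Review of the counting theorem of Cluckers--Comte--Loeser}

A \emph{block} in $\Q_p^N$ is either a point, or a smooth subanalytic set of pure dimension $m>0$ contained in a smooth semialgebraic set of pure dimension $m$. The following is a $p$-adic form of the Pila--Wilkie theorem.

\begin{tm}[{\cite[Section~4.2]{ccl}}]\label{ccl}
Let $W\subseteq\Q_p^N$ be subanalytic and let $\varepsilon>0$. For $T\geq1$, the points of $W\cap\Q^N$ of height at most $T$ are covered by $O(T^\varepsilon)$ blocks contained in $W$. The semialgebraic sets in the definition of these blocks can be taken from one semialgebraic family, independent of $T$.
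\end{tm}

We will apply it in the following form.

\begin{co}\label{counting}
The points of $W\cap\Q^N$ of height at most $T$ lie on $O(T^\varepsilon)$ irreducible subvarieties $V\subseteq\mathbb{A}^N_{\Q_p}$, for each of which $W$ contains a nonempty open subset of $V^{\mathrm{sm}}(\Q_p)$. The case where $V$ is a point is allowed.
\end{co}

\begin{proof}
By quantifier elimination, each member of a semialgebraic family is a union of boundedly many open subsets of sets $Y(\Q_p)$, with $Y$ algebraic of bounded degree. Stratify $Y$ by iterated singular loci. An open subset of $Y(\Q_p)$ that meets a smooth stratum of dimension $m'$ has dimension at least $m'$. Hence a block $\beta$ of dimension $m$ from Theorem~\ref{ccl} lies in a union of boundedly many irreducible varieties $V$ of dimension at most $m$.

Those $V$ with $\dim(\beta\cap V)<m$ meet $\beta$ in a nowhere dense set, so the others already cover $\beta$. For each of the others, $\beta\cap V$ has dimension $\dim V$, and so contains an open subset of $V^{\mathrm{sm}}(\Q_p)$.
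\end{proof}

\subsection{Review of Gao's Ax--Schanuel theorem}\label{gaosection}

Let $X$ be a smooth irreducible complex curve and let $D\to X$ be a nonzero polarized abelian scheme. We work in the field of meromorphic germs at a point of $X$. Choose a symplectic basis of the rational first homology of the fibers, and use its first half as a basis of $\Lie D$. The second half then has a coordinate matrix $\tau$ with values in the Siegel upper half space. By a \emph{period} we mean any linear combination of the homology basis with constant complex coefficients. Its coordinates lie in the field
\[
E:=\C(X)(\tau).
\]

\begin{tm}[Gao]\label{as}
Assume that $D$ has no isotrivial factor. Let $x$ be a germ of a holomorphic section of $D$, and let $w$ be the coordinate vector of a logarithm of $x$. Let $h$ be the least relative dimension of an abelian subscheme, defined over a finite cover of $X$, that contains a nonzero multiple of $x$. Then
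\[
\trdeg_E E(x,w)\geq h.
\]
\end{tm}

We explain how to read this off from \cite[Theorem~1.1]{gao20}. After an isogeny and a finite base change, $D$ is pulled back from a universal principally polarized abelian variety. That theorem says that the Zariski closure of the one-dimensional germ $(\tau,w,x)$ has dimension at least $1+\dim Y$, where $Y$ is the smallest bi-algebraic subvariety containing $x$. By \cite[Proposition~1.1]{gao17}, $Y$ is a translate of an abelian subscheme over a bi-algebraic base by a torsion section and a constant section. The constant section is trivial by our assumption. So $\dim Y\geq\beta+h$, where $\beta$ is the dimension of that base. Finally $\trdeg_\C\C(\tau)\leq\beta$, whence $\trdeg_\C E\leq 1+\beta$.

\subsection{Complex and $p$-adic logarithms}\label{logs}

Let $G\to S$ be a smooth separated commutative group scheme of finite type, let $K$ be a finite extension of $\Q_p$, and let $U\subseteq S(K)$ be compact and open. The formal exponential along the zero section converges on a compact open family $\Lambda\subset\Lie G|_U$ of $\calO_K$-lattices. It maps $\Lambda$ isomorphically onto a compact open family of subgroups of the fibers. If $Nx\in\exp(\Lambda)$ for some $N\geq1$, put $\log_p x:=N^{-1}\exp^{-1}(Nx)$. This is a $K$-analytic map on an open subset of $G(K)$, and it is a homomorphism on fibers.

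Fix an embedding of abstract fields $K\subset\C$, a point $s^0\in S(K)$ and an algebraic frame of $\Lie A$ near $s^0$. Suppose that $S$ is a curve, with algebraic local coordinate $z$ at $s^0$.

\begin{lm}\label{comparison}
Let $\xi$ be a section of $A$ defined over an \'etale neighborhood of $s^0$ in $S_K$, with residue field $K$ at the marked point. Then the series $\log_p\xi\in K[[z]]^g$ converges over $\C$, and it differs from a complex logarithm of $\xi$ by a period.
\end{lm}

\begin{proof}
Let $A^\natural$ be the universal vector extension of $A$. Its Lie algebra is the first de Rham homology, with the Gauss--Manin connection $\nabla$. The logarithmic derivative is an algebraic $\Lie A^\natural$-valued $1$-form $\theta$ on $A^\natural$. It is additive on sections and satisfies $(\exp y)^*\theta=\nabla y$, see \cite[Appendix]{bp}. The last equality is an identity of formal series along the zero section, so it holds for both the complex and the $p$-adic exponential.

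Lift $\xi$ to a local algebraic section $\xi^\natural$ of $A^\natural$. The group $A^\natural_{s^0}(K)$ is an extension of a compact group by a vector group, so near $s^0$ some multiple of $\xi^\natural$ lies in the image of the $p$-adic exponential. Therefore the $p$-adic and the complex logarithm of $\xi^\natural$ both solve $\nabla y=\xi^{\natural*}\theta$. Their difference is a formal horizontal section, hence a constant complex combination of the homology basis. Now project to $\Lie A$.
\end{proof}

\section{Main Results}\label{results}

We keep the data $S$, $A$, $\Gamma$, $Z$ of the introduction. We may assume $Z\neq A$, since otherwise no point is exceptional. Condition \eqref{exceptional} makes sense for points with values in any $\Q$-algebra.

\begin{df}\label{large}
Let $S$ be a curve. We say that $A$ has \emph{large monodromy} if $g\geq2$ and the monodromy group of every component of $S(\C)$ is Zariski dense in $\Sp_{2g}$. We write $e$ for the supremum of the number of distinct nonconstant maps from an irreducible complex curve to $S_\C$ along which the pullbacks of $A$ have isogenous geometric generic fibers.
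\end{df}

If $A$ has large monodromy, then its pullback along any nonconstant map of curves is geometrically simple and nonisotrivial, with geometric endomorphism ring $\Z$. We show in Lemma~\ref{isogeny} that $e\leq42|\chi(S(\C))|$.

\begin{tm}\label{main}
Assume that $S$ is a curve and that $A$ has large monodromy. For every $d>er$ and every $\varepsilon>0$, the number of exceptional closed points of degree $d$ and height at most $T$ is $O(T^\varepsilon)$.
\end{tm}

\begin{tm}\label{second}
Let $S$ and $A$ be arbitrary.
\begin{enumerate}
\item Let $R$ be a finite product of finite extensions of $\Q_p$ with $\dim_{\Q_p}R>r$. Then the closure of the set of exceptional points of $S(R)$ has measure zero. In particular it is nowhere dense.
\item The closed points of $S$ that are not exceptional are Zariski dense.
\item If $S$ is open in $\mathbb{A}^m_F$ for a number field $F$ with $[F:\Q]>r$, then the exceptional points have natural density zero in the lattice $\calO_F^m$.
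\end{enumerate}
\end{tm}

Both proofs begin by interpolating the sections.

\begin{lm}\label{interpolation}
Let $G\to S$, $K$ and $U$ be as in Section~\ref{logs}, and let $\Gamma\subseteq G(S)$ be finitely generated of rank $r$. Suppose that $\calK\subseteq G(K)$ is a compact open set lying over $U$, whose fibers are subgroups, and which contains $\sigma(U)$ for all $\sigma\in\Gamma$. Let $N$ be sufficiently divisible, so that $N\Gamma$ is free, with basis $P_1,\dots,P_r$. Then for each $\gamma\in\Gamma$ the formula
\begin{equation}\label{phi}
\varphi_\gamma(s,a):=\gamma(s)+\exp\Big(\sum_{j}a_j\log_pP_j(s)\Big)
\end{equation}
defines an analytic map $U\times\Z_p^r\to G(K)$. For $a\in\Z^r$ it agrees with the section $\gamma+\sum a_jP_j$.
\end{lm}

\begin{proof}
Since $G\to S$ is smooth and $\calK$ is compact, $\calK$ is covered by finitely many translates of $\exp(\Lambda)$ by local analytic sections. So the images of the groups $\calK_s$ in $G_s(K)/\exp(\Lambda_s)$ have bounded order, and $N\calK\subseteq\exp(\Lambda)$ for $N$ sufficiently divisible. Then $\log_pP_j(s)\in\Lambda_s$, and $\Lambda_s$ is a $\Z_p$-module.
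\end{proof}

The next three statements are needed only for Theorem~\ref{main}, and in them we assume its hypotheses on $S$ and $A$.

\begin{lm}\label{isogeny}
We have $e\leq42\,|\chi(S(\C))|$.
\end{lm}

\begin{proof}
It is enough to bound by $42|\chi(S')|$ the number of maps as in Definition~\ref{large} that land in a given component $S'$ of $S(\C)$. The period map of $S'$ is nonconstant, so $S'$ is hyperbolic. Consider the preimage in the Siegel space $\mathbb{H}_g$ of the closure of the image of $S'$ in moduli. Let $\calD$ be its irreducible component that contains the image of the universal cover of $S'$.

The stabilizer $H$ of $\calD$ in $\Sp_{2g}(\R)$ is closed and contains the monodromy group. By Zariski density its Lie algebra is an ideal. It is not the whole Lie algebra, because $\dim\calD=1<\dim\mathbb{H}_g$. Thus $H$ is discrete, and it acts properly on the normalization $\widetilde\calD$. Let $O$ be the quotient of $\widetilde\calD$ by the image of $H$, a hyperbolic orbifold. It is covered by the quotient of $\widetilde\calD$ by the intersection of $H$ with a torsion-free congruence subgroup, which is an algebraic curve. So $O$ has finite area. By Siegel's bound for Fuchsian groups, this area is at least $\pi/21$.

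The period map induces a nonconstant holomorphic map $f\colon S'\to O$. By the Schwarz lemma, the pullback of the area form has mass at most $2\pi|\chi(S')|$. By Picard's theorem $f$ therefore has no essential singularity at the punctures, and it has degree at most $42|\chi(S')|$.

Now let $s_1,s_2\colon X\to S'$ be nonconstant, with $s_1^*A$ and $s_2^*A$ geometrically isogenous. As the endomorphism rings are $\Z$, the isogeny respects the polarizations up to a positive scalar. So local lifts of $s_1$ and $s_2$ to $\calD$ differ by a constant element of $\Sp_{2g}(\R)$. This element carries a germ of $\calD$ into $\calD$, hence lies in $H$. Therefore $f\circ s_1=f\circ s_2$, and there are at most $\deg f$ possibilities for $s_2$.
\end{proof}

\begin{pr}\label{complex}
Let $P_1,\dots,P_r\in A(S)$ be linearly independent and let $m>r$. Let $s_1,\dots,s_m\colon X\to S_\C$ be nonconstant maps from a smooth irreducible complex curve, such that the $A_i:=s_i^*A$ are pairwise geometrically nonisogenous. Near a point of $X$, let $L_{ij}$ be the sum of a logarithm of $P_j\circ s_i$ and a period of $A_i$, and let $\varpi_i$ be a period of $A_i$. Suppose that $a_1,\dots,a_r$ are holomorphic germs such that, for each $i$, the section
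\[
x_i:=\exp\Big(\sum_ja_jL_{ij}+\varpi_i\Big)
\]
takes its values in $Z$. Then $a_1,\dots,a_r$ are constant.
\end{pr}

\begin{proof}
We may assume $r\geq1$. Put $D=\prod_iA_i$, and take the coordinates and the field $E$ of Section~\ref{gaosection}, compatibly with the product. An abelian subscheme of a power $D^q$ is a product of abelian subschemes of the $A_i^q$, and each of these is cut out, up to finite index, by integral linear relations.

First apply Theorem~\ref{as} to the section $(P_j\circ s_i)_{i,j}$ of $D^r$. It is algebraic, and $h=rmg$. Since periods have coordinates in $E$, we find that
\begin{equation}\label{independent}
\text{the $rmg$ coordinates of the $L_{ij}$ are algebraically independent over $E$.}
\end{equation}

Let $J$ be the set of $i$ for which a nonzero multiple of $x_i$ lies in the group generated by the $P_j\circ s_i$, and let $I$ be its complement. Apply Theorem~\ref{as} again, to the section of $D^{r+1}$ obtained by adjoining $(x_i)_i$. This time $h=rmg+g|I|$. The section and its logarithm are defined over $E(L,a,x)$. For $i\in J$ the point $x_i$ is algebraic over $\C(X)$. For $i\in I$ it has transcendence degree at most $g-1$, because it lies in $Z$. Hence
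\[
rmg+g|I|\ \leq\ rmg+\trdeg_{E(L)}E(L,a)+(g-1)|I|,
\]
that is,
\begin{equation}\label{boundI}
|I|\leq\trdeg_{E(L)}E(L,a).
\end{equation}

For $i\in J$, taking logarithms of the relation that defines $J$ gives
\begin{equation}\label{linear}
\sum_j(a_j-b_{ij})L_{ij}=c_i,\qquad b_i=(b_{ij})_j\in\Q^r,\quad c_i\in E^g.
\end{equation}
These are $g|J|$ linear equations for $a$ over $E(L)$, of rank $\min(g|J|,r)$ by \eqref{independent}. If $g|J|\leq r$, then \eqref{boundI} gives $|I|\leq r-g|J|$. This would imply $m=|I|+|J|\leq r$. So $g|J|\geq r+1$.

Write the individual equations in \eqref{linear} as
\[
\ell_\rho\cdot a=\ell_\rho\cdot b_{i(\rho)}+c_\rho,\qquad 1\leq\rho\leq g|J|,
\]
where $\ell_\rho$ is a row vector of length $r$. Since they have a solution, any $r+1$ of the rows $(\ell_\rho,\ \ell_\rho\cdot b_{i(\rho)}+c_\rho)$ have determinant zero. By \eqref{independent} this is a polynomial identity over $E$ in the entries of the $\ell_\rho$, which we may therefore specialize. Setting $\ell_\rho=0$ and keeping the other rows generic shows that $c_\rho=0$. Setting $\ell_\rho=\ell_{\rho'}$, generic, then shows that $b_{i(\rho)}=b_{i(\rho')}$. Thus all $b_i$ equal a single vector $b$, and $\ell_\rho\cdot(a-b)=0$ for all $\rho$. The rank is $r$, so $a=b$.
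\end{proof}

We now transfer this to the $p$-adic maps \eqref{phi}.

\begin{pr}\label{padic}
Let $\varphi_\gamma$ be as in Lemma~\ref{interpolation}, for a group scheme that restricts to $A$ over $S$, and let $d>er$. Let $s_1(u),\dots,s_d(u)\in U\cap S(K)$ and $a(u)\in\Z_p^r$ be analytic functions of $u\in\Q_p$ near $0$. Assume that the $s_i$ are pairwise distinct, nonconstant and algebraic over $K(u)$, and that
\[
\varphi_\gamma(s_i(u),a(u))\in Z\qquad\text{for all $i$ and $u$.}
\]
Then for some $i$ we have $\varphi_\gamma(s,a(0))\in Z$ for all $s\in S(K)$ near $s_i(0)$.
\end{pr}

\begin{proof}
Fix an embedding $K\subset\C$. The algebraic power series $s_i(u)$ converge over $\C$. They define distinct nonconstant maps $X\to S_\C$ from a smooth irreducible curve, on which $u$ is a local coordinate at some point. Since $d>er$, after renumbering there is an $m>r$ such that $s_1^*A,\dots,s_m^*A$ are pairwise geometrically nonisogenous.

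Put $a^0=a(0)$ and fix $i\leq m$. Let $z$ be an algebraic local coordinate at $s_i(0)$. By smoothness there is a section $\xi_i$ as in Lemma~\ref{comparison} that passes through the point $\varphi_\gamma(s_i(0),a^0)$. A nonzero multiple of $\gamma$ lies in the span of the $P_j$, so $\log_p\gamma=\sum q_j\log_pP_j$ with $q_j\in\Q$. Near $(0,a^0)$ we therefore have
\begin{equation}\label{local}
\varphi_\gamma(z,a)=\xi_i(z)+\exp\Big(\sum_j(a_j+q_j)\log_pP_j(z)-\log_p\xi_i(z)\Big).
\end{equation}
The argument of the exponential vanishes at $(0,a^0)$, so \eqref{local} is an identity of power series in $z$ and $a-a^0$ with coefficients in $K$. By Lemma~\ref{comparison} the right hand side also converges over $\C$. It defines a holomorphic germ $\psi_i(z,a)$ with the same Taylor series as $\varphi_\gamma$. Writing $\log\xi_i$ for a complex logarithm, we have
\begin{equation}\label{psi}
\psi_i=\exp\Big(\sum_j(a_j+q_j)\log_pP_j+(\log\xi_i-\log_p\xi_i)\Big)
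\end{equation}
over $\C$.

The conditions $\psi_i(s_i(u),a)\in Z$, for $i\leq m$, form a system of complex analytic equations in $(u,a)$, of which $a(u)$ is a formal solution. By Artin's approximation theorem \cite[Theorem~1.2]{artin}, it has a convergent solution $\widetilde a(u)$ with $\widetilde a(0)=a^0$. By \eqref{psi} and Lemma~\ref{comparison}, Proposition~\ref{complex} applies to the germs $\widetilde a_j+q_j$. So $\widetilde a(u)=a^0$ identically.

Thus $\psi_1(s_1(u),a^0)\in Z$ for all small $u$. Because $s_1$ is nonconstant, the local equations of $Z$ vanish on the power series $\psi_1(z,a^0)$. This is also the power series of $\varphi_\gamma(z,a^0)$, which proves the claim with $i=1$.
\end{proof}

With these preparations we can prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $B$ be the smooth completion of $S$, and let $t\colon B\to\mathbb{P}^1_\Q$ be the function used to define the height. We ignore its finitely many poles. Let $G\to B$ be the N\'eron model of $A$ \cite[Section~1.4]{blr}. The elements of $\Gamma$ extend to sections of $G$, and we replace $Z$ by its closure in $G$.

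Choose a prime $p$ such that, over $\Z_p$, the curve $B$ has a proper model, $G$ extends to a smooth separated group scheme $\mathcal{G}$ of finite type over that model, and generators of $\Gamma$ extend to sections. Let $K$ be the compositum of the finitely many extensions of $\Q_p$ of degree at most $d$. Lemma~\ref{interpolation} applies to $G\to B$ with $U=B(K)$ and $\calK=\mathcal{G}(\calO_K)$. Let $\gamma$ run through representatives of the finite group $\Gamma/N\Gamma$.

Let $\widetilde W$ be the set of tuples $(s_1,\dots,s_d,a,\gamma)$, with $a\in\Z_p^r$, such that
\begin{enumerate}
\item the $s_i$ are distinct points of $S(K)$ and are not poles of $t$;
\item each $s_i$ is an isolated point of $\{s\in B(K):\varphi_\gamma(s,a)\in Z\}$;
\item the polynomial $\prod_i(Y-t(s_i))$ has coefficients in $\Q_p$.
\end{enumerate}
Let $W\subseteq\Q_p^d$ be the set of the monic polynomials in (3). By (S1), and because the conditions are first-order, $\widetilde W$ and $W$ are subanalytic.

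Let $s$ be an exceptional closed point of degree $d$, and let $\sigma=\gamma+\sum a_jP_j$ be as in \eqref{exceptional}. The $d$ embeddings $\Q(s)\to K$ give distinct points $s_1,\dots,s_d$. They all belong to the finite set $\sigma^{-1}(Z)$, so $(s_1,\dots,s_d,a,\gamma)\in\widetilde W$. Hence the characteristic polynomial $f_s$ of $t(s)$ over $\Q$ lies in $W\cap\Q^d$. If $s$ has height at most $T$, then $f_s$ has height at most $(2T)^d$. By Corollary~\ref{counting}, applied with $\varepsilon/d$, these polynomials lie on $O(T^\varepsilon)$ irreducible varieties $V$ such that $W$ contains a nonempty open subset of $V^{\mathrm{sm}}(\Q_p)$.

We claim that for each such $V$ the polynomials in $V(\Q_p)$ have a common root. This is clear if $V$ is a point. Otherwise, parameterize a polydisc in $W\cap V^{\mathrm{sm}}(\Q_p)$ by $\dim V$ of the coordinates of $\mathbb{A}^d$. By (S3), after shrinking the polydisc we can lift it to an analytic map
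\[
u\longmapsto(s_1(u),\dots,s_d(u),a(u),\gamma)\in\widetilde W .
\]
The functions $t(s_i(u))$ are roots of a polynomial whose coefficients are algebraic in $u$, so the $s_i$ are algebraic. If one of them is constant, then the corresponding value of $t$ is a root of every polynomial in the polydisc. The polydisc is Zariski dense in $V$, and the claim follows. If none is constant, restrict to a line through the center of the polydisc on which none is constant. Proposition~\ref{padic} then contradicts condition (2). This proves the claim.

Each $f_s$ is a power of the minimal polynomial of $t(s)$. So all the points $s$ with $f_s\in V$ lie over a single closed point of $\mathbb{P}^1_\Q$, and there are at most $\deg t$ of them. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
If $\dim S=0$ no point is exceptional, so assume $\dim S\geq1$.

(1) Write $R=\prod_vK_v$, and put $d_v=[K_v:\Q_p]$ and $d=\sum d_v$. The assertion is local, so we work on a product $U=\prod_vU_v$ of compact open sets $U_v\subseteq S(K_v)$. As $A\to S$ is proper, Lemma~\ref{interpolation} applies over each $U_v$, with $\calK$ the whole preimage of $U_v$. We use the same $N$ and the same $P_j$ for all $v$.

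For $\gamma\in\Gamma$ and $a\in\Z_p^r$ put
\[
X_{\gamma,a,v}:=\{s\in U_v:\varphi_\gamma(s,a)\in Z\}.
\]
Let $Y_\gamma\subseteq\Z_p^r$ be the set of $a$ such that $\dim X_{\gamma,a,v}\leq d_v(\dim S-1)$ for every $v$. By (S1) and (S2), the set
\[
X_\gamma:=\bigcup_{a\in Y_\gamma}\ \prod_vX_{\gamma,a,v}\ \subseteq\ U
\]
is subanalytic, of dimension at most
\[
r+d(\dim S-1)<d\dim S=\dim U.
\]
So its closure has measure zero.

If $\sigma=\gamma+\sum a_jP_j$ is not contained in $Z$, then $\sigma^{-1}(Z)$ is an algebraic set of dimension less than $\dim S$, and hence $a\in Y_\gamma$. Therefore every exceptional point of $U$ lies in $X_\gamma$ for one of the finitely many representatives $\gamma$ of $\Gamma/N\Gamma$.

(2) Let $S'\subseteq S$ be open and nonempty. Choose $K$ with $[K:\Q_p]>r$ and $S'(K)\neq\emptyset$. The points of $S'(K)$ that are algebraic over $\Q$ are dense, as one sees from local \'etale maps to affine space. By (1), one of them is not exceptional.

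(3) Take $R=F\otimes\Q_p$. In $(\calO_F\otimes\Z_p)^m$, consider the union of the closure of the exceptional points with the set of points that do not lie in $S(R)$. It is compact, and by (1) it has measure zero. So it is covered by finitely many residue classes of arbitrarily small total measure. The density of a residue class in $\calO_F^m$ equals its measure.
\end{proof}

\begin{rmk}
The inequality in Theorem~\ref{second}(1) cannot be weakened to $\dim_{\Q_p}R\geq r$. Let $S$ be an elliptic curve over $\Q$ with a rational point $P$ of infinite order. Take $A=S\times S$, let $\Gamma$ be generated by the constant section $P$, and let $Z$ be the diagonal. The exceptional points are the multiples of $P$, and their closure in $S(\Q_p)$ is open. This example also explains why isotrivial factors are excluded in the conjecture.
\end{rmk}

\section{Consequences}\label{consequences}

Let $(\mathcal{C},p_1,\dots,p_n)\to S$ be a family of smooth $n$-pointed curves of genus $g$ over a smooth irreducible $\Q$-variety, with Jacobian $J\to S$. Call a closed point $s$ \emph{Abel--Jacobi general} if, for every vector $(k;a_1,\dots,a_n)$, the line bundle \eqref{bundle} has the same number of sections on $\mathcal{C}_s$ as on the generic fiber. Equivalently, $s$ lies on none of the Abel--Jacobi pullbacks of Brill--Noether loci that are proper subsets of $S$.

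\begin{co}\label{families}
The Abel--Jacobi general points are Zariski dense in $S$. Moreover:
\begin{enumerate}
\item if $S$ is open in $\mathbb{A}^m_F$ and $[F:\Q]>n$, they have density one in $\calO_F^m$;
\item if $S$ is a curve, $J$ has large monodromy and $d>en$, then all but $O(T^\varepsilon)$ of the points of degree $d$ and height at most $T$ are Abel--Jacobi general.
\end{enumerate}
\end{co}

\begin{proof}
Let $\Gamma\subseteq J(S)$ be generated by $\omega(-(2g-2)p_1)$ and the $\calO(p_i-p_1)$. Its rank is at most $n$. By Riemann--Roch, the number of sections of a line bundle of degree $q$ can jump only if $0\leq q\leq2g-2$. For $q$ in this range and $1\leq j\leq g$, the set
\[
Z_{q,j}:=\{L\in J:\ h^0(L(qp_1))\geq j\}
\]
is closed. A point that is not Abel--Jacobi general is exceptional for $\Gamma$ and one of these finitely many sets. Statements (1) and (2) now follow from Theorem~\ref{second}(3) and Theorem~\ref{main}. A finite union of nowhere dense sets is nowhere dense, so the proof of Theorem~\ref{second}(2) gives the first assertion.
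\end{proof}

For the universal family the generic values are known, and we obtain a statement about individual curves.

\begin{pr}\label{curves}
For all $g\geq2$ and $n\geq1$ there is a Zariski dense set of pointed curves $(C,p_1,\dots,p_n)\in\calM_{g,n}(\Qb)$ such that
\begin{equation}\label{expected}
h^0\big(C,\calO(a_1p_1+\dots+a_np_n)\big)=\max\Big(0,\ \sum_ia_i-g+1\Big)
\end{equation}
for every $(a_1,\dots,a_n)\in\Z^n$ with at least one negative entry.
\end{pr}

\begin{proof}
We apply Corollary~\ref{families} to a fine moduli space of pointed curves with level structure. It then suffices to check \eqref{expected} for a fixed vector and general marked points. In characteristic zero, vanishing to order $a$ at a general point imposes $\min(a,\dim V)$ conditions on a space $V$ of sections of a line bundle.

Write the divisor as $D_+-D_-$, with $D_+$ and $D_-$ effective and disjoint. Applying this fact to $H^0(\omega_C)$ and using Riemann--Roch gives
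\[
h^0(D_+)=\max(1,\ \deg D_+-g+1).
\]
Applying it to $H^0(D_+)$ gives $h^0(D_+-D_-)=\max(0,\ h^0(D_+)-\deg D_-)$. Since $\deg D_-\geq1$, this is \eqref{expected}.
\end{proof}

On such a curve, a divisor of degree less than $g$ supported on the marked points is linearly equivalent to an effective divisor only if it is itself effective. In degree zero this says that the curve lies on no nontrivial untwisted double ramification locus. In degree $g-1$ it says that the curve avoids all the corresponding proper pullbacks of the theta divisor.

Finally, one can take for $Z$ the family of curves itself, embedded in $J$ by $p_1$, and for $\Gamma$ any finitely generated group of sections of $J$. At a point $s$ that is not exceptional, every point of $\mathcal{C}_s$ in $\Gamma_s$ is then the value of a section of $\mathcal{C}\to S$ that belongs to $\Gamma$. Theorems~\ref{main} and~\ref{second} thus determine $\mathcal{C}_s\cap\Gamma_s$ for most fibers in the degrees they cover, whatever the rank of $\Gamma$ is compared with $g$.

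\end{document}
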